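\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\lf}{{\mathfrak l}}
\newcommand{\nf}{{\mathfrak n}}
\newcommand{\pf}{{\mathfrak p}}
\newcommand{\tf}{{\mathfrak t}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
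\newcommand{\wX}{\widetilde X}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Analytic torsion and large primes]
{Analytic torsion and large primes in the torsion of the cohomology of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the primes that divide the torsion in the cohomology of a $p$-adic tower of congruence subgroups. The group has fundamental rank one, and the coefficient module is fixed, with highest weight outside finitely many explicit hyperplanes. We prove that infinitely many primes occur. More precisely, at every sufficiently large level $p^n$ there is torsion at primes $\ell\equiv\pm1 \pmod{p^{n-k}}$, with $k$ fixed, and the logarithm of its order grows at least like a power of the index with exponent greater than $1/2$. This torsion lies in a direct summand that has no rational cohomology and no boundary cohomology. The result holds in every $\Q$-rank and covers the Bianchi groups, $\SL(3,\Z)$ and $\SL(4,\Z)$. The proof rests on an exact formula for Reidemeister torsion as a sum over closed geodesics.
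\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we use analytic torsion to show that infinitely many primes divide the torsion in the cohomology of a congruence tower with fixed coefficients. The question comes from number theory. By the work of Scholze \cite{Sc}, Hecke eigenclasses modulo $\ell$ for $\GL(N)$ give rise to Galois representations modulo $\ell$, so one would like to know which $\ell$ occur. Computations exhibit many large and seemingly sporadic primes \cite{Se}, \cite{AGMY}. The known growth theorems estimate only the order of the torsion, and they leave open the possibility that it is a product of powers of a few small primes.

\subsection{Growth of torsion}
Let $\bG\subset\GL(N)$ be a connected, simply connected, $\Q$-simple group of absolute rank $r$. Put $G=\bG(\R)$. Let $K_\infty$ be a maximal compact subgroup with Cartan involution $\theta$, and give $\wX=G/K_\infty$ the metric defined by the Killing form. Throughout we assume that
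\[
\delta(\wX):=\rk_\C G-\rk_\C K_\infty=1 .
\]
Then $d=\dim\wX$ is odd. Fix a subgroup $\Gamma_0$ of finite index in $\bG(\Z)$ and a prime $p$, and put
\[
\Gamma_n=\{\gamma\in\Gamma_0\colon \gamma\equiv 1\bmod p^n\}.
\]
Let $\tau$ be an algebraic representation of $\bG$ on a $\Q$-vector space $V\neq0$, and let $L\subset V$ be a $\Gamma_0$-stable lattice.

Suppose that no irreducible constituent of $V_\C$ is isomorphic to its twist by $\theta$. For cocompact $\Gamma_0$, Bergeron and Venkatesh \cite{BV} proved that the torsion of $H^*(\Gamma_n,L)$ grows exponentially with the index. They did so by approximating the $L^2$-torsion by analytic torsion. Growth theorems of this kind hold for several groups of $\Q$-rank one \cite{Pf}, \cite{MR1}, \cite{MR2}. In arbitrary rank, Matz and M\"uller \cite{MM} defined a regularized analytic torsion by means of Arthur's trace formula, and proved the approximation theorem under two hypotheses on intertwining operators. Berland \cite{Be} obtained an error term when the spectral gap is large.

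These results give no information about prime factors. The heuristics of \cite{BV} suggest that a prime $\ell$ occurs with a likelihood of about $1/\ell$. It is easy to produce $\ell$-torsion if the level may be divisible by $\ell$. Also, every prime occurs in some finite cover of a closed hyperbolic $3$-manifold \cite{Su}, but these covers need not be congruence covers. We know of no earlier general result that produces infinitely many primes in the tower $(\Gamma_n)$.

\subsection{Large primes}
Let $\mathfrak h$ be a $\theta$-stable fundamental Cartan subalgebra of the Lie algebra of $G$. Its split part is a line, and we let $H_1$ be a unit vector in it. Let $W$ be the absolute Weyl group and $\rho$ the half sum of a system of positive roots. Put
\begin{equation}\label{gap}
b(\tau)=\min_{\Lambda,\,w\in W}\big|w(\Lambda+\rho)(H_1)\big|,\qquad
\rho_1=\frac12\sum_{\alpha(H_1)>0}\alpha(H_1),\qquad b_0=v-\rho_1 .
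\end{equation}
Here $\Lambda$ runs over the highest weights of $V_\C$, and $v$ is the exponential growth rate of the volume of balls in $\wX$. We have $v=2\|\rho_0\|$, where $\rho_0$ is the half sum of the positive restricted roots of $G$, so that $b_0\ge\rho_1>0$. The condition $b(\tau)>b_0$ holds as soon as the highest weights avoid finitely many affine hyperplanes. Our main result is the following.

\begin{theo}\label{theo-main}
Assume that $b(\tau)>b_0$. There exist $k\ge0$ and $c>0$ such that for all sufficiently large $n$,
\begin{equation}\label{main-bound}
\sum_{q}\ \sum_{\ell\equiv\pm1 \bmod p^{n-k}}\log\big|H^q(\Gamma_n,L)[\ell^\infty]\big|
\ \ge\ c\,[\Gamma_0:\Gamma_n]^{\frac12+\frac{r}{2\dim\bG}},
\end{equation}
where $\ell$ runs over primes. In particular, infinitely many primes divide the order of the torsion of $H^*(\Gamma_n,L)$ for some $n$.
\end{theo}

There is no condition on $p$ or on the $\Q$-rank. For the most familiar groups the theorem reads as follows.

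\begin{cor}\label{cor-ex}
Let $p$ be any prime. In each of the following cases there are $k$ and $c>0$ such that, for all large $n$, the torsion at the primes $\ell\equiv\pm1\pmod{p^{n-k}}$ has at least the stated order.
\begin{enumerate}
\item Let $F$ be imaginary quadratic, $\Gamma_0=\SL(2,\cO_F)$, and $L=\Sym^{a_1}\cO_F^2\otimes_{\cO_F}\overline{\Sym^{a_2}\cO_F^2}$ with $|a_1-a_2|\ge3$. In $H^2(\Gamma_n,L)$ the order is at least $\exp(cp^{4n})$.
\item Let $\Gamma_0=\SL(3,\Z)$, and let $V$ have highest weight $a_1\omega_1+a_2\omega_2$ with $|a_1-a_2|\ge4$. In $H^3(\Gamma_n,L)$ the order is at least $\exp(cp^{5n})$.
\item Let $\Gamma_0=\SL(4,\Z)$, and let $V$ have highest weight $a_1\omega_1+a_2\omega_2+a_3\omega_3$ with $|a_1-a_3|\ge5$. In $H^*(\Gamma_n,L)$ the order is at least $\exp(cp^{9n})$.
\end{enumerate}
\end{cor}

Here the $\omega_i$ are the fundamental weights. For example, infinitely many primes divide the torsion of $H^3(\Gamma(2^n),\Sym^4\Z^3)$, where $\Gamma(2^n)\subset\SL(3,\Z)$ is the principal congruence subgroup.

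\subsection{Cuspidal torsion}
The torsion that we find is explained neither by characteristic zero nor by the boundary. Let $K_n$ be the group of elements of $\bG(\Z_p)$ that are congruent to $1$ modulo $p^n$. By strong approximation there is $n_0\ge2$ such that $\Gamma:=\Gamma_{n_0}$ is dense in $K:=K_{n_0}$. For $n\ge n_0$ the quotient $\Gamma/\Gamma_n=K/K_n$ is a $p$-group.

We call an irreducible smooth complex representation $\sigma$ of $K$ \emph{cuspidal} if it has no non-zero vector fixed by $\Gamma\cap N_Q$, for every proper parabolic $\Q$-subgroup $Q$ with unipotent radical $N_Q$. The set of cuspidal representations of $K/K_n$ is Galois stable. Hence the sum $e_n$ of their central idempotents lies in $\Z[1/p][K/K_n]$.

\begin{theo}\label{theo-cusp}
Assume that $b(\tau)>b_0$. Then \eqref{main-bound} holds with $e_nH^q(\Gamma_n,L[1/p])$ in place of $H^q(\Gamma_n,L)$. Moreover, $e_n$ annihilates $H^*(\Gamma_n,V)$ and the cohomology of the Borel--Serre boundary of $\Gamma_n\bs\wX$ with coefficients in $L[1/p]$.
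\end{theo}

In the cases of Corollary \ref{cor-ex} write $\Gamma_0=\SL(N,\cO_F)$ and extend $\tau$ to $\GL(N)$. Let $Y_n$ be the adelic locally symmetric space of $\GL(N)$ over $F$ of principal level $p^n$.

\begin{cor}\label{cor-hecke}
In each case of Corollary \ref{cor-ex} there are infinitely many primes $\ell$ with the following property. For some $n$, the space $e_nH^*(Y_n,L\otimes\overline\F_\ell)$ contains a Hecke eigenclass, although $e_nH^*(Y_n,V)=0$.
\end{cor}

By \cite[Theorem I.3]{Sc}, each of these eigenclasses has an attached semisimple representation $\operatorname{Gal}(\overline F/F)\to\GL(N,\overline\F_\ell)$. For $F=\Q$ that theorem relies on Arthur's endoscopic classification.

\begin{remark}
Compatibility with the local Langlands correspondence at $p$ (see \cite{He}) should force these Galois representations to be irreducible. We do not prove this. Our method also does not reach the weights with $b(\tau)\le b_0$, which include the trivial one. Nor does it show that large primes account for a positive proportion of the exponential growth.
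\end{remark}

\subsection{An exact formula for the torsion}
The manifold $X=\Gamma\bs\wX$ is the interior of a compact manifold with boundary. Let $Z$ be the double of the latter, so that $Z=X\sqcup X$ if $X$ is compact. Every $\sigma$ as above can be realized over a field $E=\Q(\mu_{p^j})$. For a prime $\lf\nmid p$ of $E$, let $\sigma_\lf$ be a $K$-stable lattice in $\sigma$ over the local ring $\cO_{E,\lf}$.

If $V\otimes\sigma$ is acyclic on $Z$, it has a Reidemeister torsion $\cR(\sigma)\in E^\times$, well defined up to a root of unity. We normalize it so that the torsion of a cochain complex $C^0\to C^1$ is the determinant of its differential. Finally, we call $\gamma\in\Gamma$ \emph{elliptic} if it is regular semisimple and lies in no proper parabolic $\Q$-subgroup.

\begin{theo}\label{theo-exact}
Assume that $b(\tau)>b_0$.
\begin{enumerate}
\item If $\sigma$ is cuspidal, then $V\otimes\sigma$ is acyclic on $X$ and on $Z$, and for $\lf\nmid p$,
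\begin{equation}\label{valuation}
\ord_\lf\cR(\sigma)=2\sum_q(-1)^{q+1}\len H^q(\Gamma,L\otimes\sigma_\lf).
\end{equation}
\item Let $f=\sum a_\sigma\tr\sigma$ be a finite integral combination of characters of cuspidal representations. Suppose that $f$ vanishes on all non-elliptic elements of $\Gamma$. Then
\begin{equation}\label{exact}
\sum_\sigma a_\sigma\log|\cR(\sigma)|=\sum_{\{\gamma\}}f(\gamma)I(\gamma).
\end{equation}
The sum runs over the elliptic conjugacy classes of $\Gamma$. The real numbers $I(\gamma)$ are given by \eqref{def-I} and satisfy $\sum|I(\gamma)|<\infty$.
\end{enumerate}
\end{theo}

For compact $X$, formulas of this type go back to Fried \cite{Fr} and Moscovici--Stanton \cite{MS}. For non-compact $X$, \eqref{exact} is a Cheeger--M\"uller theorem in arbitrary $\Q$-rank for a special class of virtual coefficient systems. The two conditions on $f$ are modeled on the simple trace formula of Deligne and Kazhdan. Thanks to them, the intertwining operators and unipotent terms studied in \cite{MM} do not appear.

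\subsection{Method of proof}
We compare the torsion of a representation with that of its Galois conjugates. The main term of the approximation theorem cancels in this comparison, and the arithmetic is read off from what remains.

Let $T\cong\Z_p^r$ be an open subgroup of an anisotropic torus at $p$. To a character $\chi$ of $T$ of order $p^n$ we attach a virtual character $f_\chi$ of $K$. For generic $\chi$, Theorem \ref{theo-exact} gives a number $R_\chi\in\Q(\mu_{p^n})$ whose logarithm is the Fourier transform at $\chi$ of a fixed summable function on $T$. A suitable quotient $u_\chi$ of conjugates of $R_\chi$ is a unit at all primes $\ell\not\equiv\pm1\pmod{p^n}$. The coordinates of $u_\chi$ in a basis of roots of unity are close to the values of a fixed element of the Banach algebra $\ell^1(T)$. If $u_\chi$ were a unit for large $n$, this element would be a non-trivial unit in the group ring of a torsion free abelian group, which is impossible. A counting argument makes this quantitative.

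The conclusion is an analogue of Zsigmondy's theorem on primitive divisors \cite{Zs}. The closest results that we know concern abelian towers: class numbers \cite{Wa} and numbers of spanning trees \cite{LV}. Our counting argument adapts the way in which summable homoclinic points produce entropy in \cite{LS}.

Section \ref{sec-prelim} contains the reduction theory that we need. We compute orbital integrals in Section \ref{sec-orb} and prove Theorem \ref{theo-exact} in Section \ref{sec-exact}. The functions $f_\chi$ are constructed in Section \ref{sec-test}. Section \ref{sec-denom} contains the result on cyclotomic numbers, and Section \ref{sec-proof} completes the proofs.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and standard facts}
From now on $b(\tau)>b_0$. The letters $c,C$ denote positive constants that may change from line to line. Let $x_0\in\wX$ be the base point and $\gf$ the Lie algebra of $\bG$. Put $\mathfrak L=\gf(\Q_p)\cap M_N(\Z_p)$. For $n\ge2$ the exponential is a bijection of $p^n\mathfrak L$ onto $K_n$. In particular $K$ is torsion free, and all non-trivial powers of an element of $K$ have the same centralizer.

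The centralizer of a regular semisimple element of $\bG$ or $\gf$ is a maximal torus. A parabolic subgroup containing the element (in its Lie algebra, in the second case) contains this torus. So the element lies in no proper parabolic defined over a given field of definition exactly when the torus is anisotropic over that field.

We give the flat bundle $V$ its admissible metric. By Kuga's formula, the Hodge Laplacian is $\tau(\Omega)-R(\Omega)$, where $\Omega$ is the Casimir element. Choosing a $\theta$-stable positive system in \eqref{gap}, we see that no constituent of $V_\C$ is isomorphic to its $\theta$-twist. By \cite[Lemma 4.1]{BV}, the operator $\tau(\Omega)-\pi(\Omega)$ is then bounded below on $(\pi\otimes\Lambda^*\pf^*\otimes V)^{K_\infty}$ by a positive constant, uniformly for all unitary representations $\pi$ of $G$. Consequently,
\begin{equation}\label{no-harm}
\text{every $L^2$-harmonic form on $X$ with values in $V\otimes\sigma$ is zero.}
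\end{equation}

On a $d$-dimensional manifold of bounded geometry, the heat kernel of a Laplace type operator with bounded coefficients satisfies
\begin{equation}\label{gauss}
|e^{-t\Delta}(z,z')|\le Ct^{-d/2}e^{-c\,d(z,z')^2/t},\qquad 0<t\le t_0 .
\end{equation}
The constants depend only on $t_0$ and on the bounds for the geometry. If two such operators agree on larger and larger balls around $z$, the difference of their heat kernels at $(z,z')$ tends to zero. Both facts follow from finite propagation speed \cite{CGT}.

\subsection{Reduction theory}
We need an exhaustion function with uniform bounds. The construction is a variant of the one in \cite{Le}.

\begin{lem}\label{lem-height}
There is a smooth proper function $h\colon X\to[1,\infty)$, all of whose derivatives of positive order are bounded, with the following properties.
\begin{enumerate}
\item $|\nabla h|\ge c$ outside a compact set.
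\item The distance in $X$ from $x$ to $x_0$ is at most $Ch(x)$. The set $\{h\le R\}$ is covered by $O(R^C)$ balls of a fixed radius.
\item $h(x)\le C(1+d(x,\gamma x))$ for all $x\in\wX$ and all elliptic $\gamma$.
\item There are finitely many proper parabolic $\Q$-subgroups $Q$, and for each of them a finite set of generators of $\Gamma\cap N_Q$, such that the following holds. Every point $x$ outside a compact subset of $X$ has a lift $gK_\infty$ such that, for one of these $Q$, all the generators $\gamma$ satisfy $g^{-1}\gamma g=1+O(e^{-ch(x)})$.
\end{enumerate}
\end{lem}

\begin{proof}
If $X$ is compact, take $h=1$. Otherwise $X$ is covered by finitely many Siegel sets \cite{Bo}. Each of them belongs to a minimal parabolic $\Q$-subgroup $P_0$ and a maximal $\Q$-split torus of $P_0$, with Lie algebra $\af_0$. It consists of the points $x=gK_\infty$ with $g=\omega e^H$, where $\omega$ lies in a compact subset of $P_0(\R)$ and $H\in\af_0$ satisfies $\alpha(H)\ge-C$ for all simple $\Q$-roots $\alpha$. The elements $e^{-H}\omega e^H$ stay in a compact set.

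Let $Q_\alpha\supset P_0$ be the maximal parabolic subgroup whose unipotent radical contains the simple root $\alpha$. Let $U_\alpha\subset\Lambda^*\gf$ be the representation generated by the line $\det\nf_{Q_\alpha}$, whose stabilizer is $Q_\alpha$. This line is the weight space of a weight $\varpi_\alpha$, which is positive on $\alpha^\vee$ and vanishes on the other simple coroots. Every other weight of $U_\alpha$ is $\varpi_\alpha-\alpha$ minus a sum of simple roots.

Fix a $\Gamma$-stable lattice and a $K_\infty$-invariant norm in $U_\alpha$. For a $\Q$-subgroup $Q$ conjugate to $Q_\alpha$, let $v_Q$ be a primitive lattice vector in $\det\nf_Q$. If $Q\ne Q_\alpha$, then $v_Q$ has a component of norm at least $c$ in one of the lower weight spaces. Hence on the Siegel set
\begin{equation}\label{busemann}
\begin{split}
-\log\|g^{-1}v_{Q_\alpha}\|&=\varpi_\alpha(H)+O(1),\\
-\log\|g^{-1}v_{Q}\|&\le\varpi_\alpha(H)-\alpha(H)+O(1)\qquad(Q\ne Q_\alpha).
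\end{split}
\end{equation}
Define $H_0\in\af_0$ by $\alpha(H_0)=1$ for all simple $\alpha$, and put
\[
\beta_Q(gK_\infty)=-\frac{\log\|g^{-1}v_Q\|}{\varpi_\alpha(H_0)},\qquad h_0=\max_Q\beta_Q ,
\]
where $Q$ runs over all maximal parabolic $\Q$-subgroups. The function $h_0$ is Lipschitz and $\Gamma$-invariant. Let $h$ be its convolution with a smooth radial kernel of mass one and radius one, plus a large constant. Then $h$ has bounded derivatives. By \eqref{busemann}, on the Siegel set we have
\[
h=M+O(1),\qquad M:=\max_\alpha\varpi_\alpha(H)/\varpi_\alpha(H_0).
\]
Thus $h$ is comparable to $1+\|H\|$. This gives properness and (2). It also gives (4), with $Q=Q_\alpha$ for the root $\alpha$ that maximizes $\alpha(H)$.

If $\gamma$ is elliptic, then $\gamma Q_\alpha\gamma^{-1}\neq Q_\alpha$. By \eqref{busemann}, the norm of $g^{-1}\gamma g$ on $U_\alpha$ is at least $ce^{\alpha(H)}$ for every $\alpha$. This proves (3).

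For (1), suppose that $\beta_Q=h_0$ at some point within distance $2$ of $x$, with $Q$ conjugate to $Q_\alpha$. Then $\beta_Q(x)\ge M-C$, and so $\varpi_\alpha(MH_0-H)\le C$. By the definition of $M$, the element $MH_0-H$ is a non-negative combination of simple coroots, and we have just bounded the coefficient of $\alpha^\vee$. Since $\alpha$ is non-positive on the other simple coroots, it follows that $\alpha(H)\ge M-C$. For large $M$, the second line of \eqref{busemann} now forces $Q=Q_\alpha$. So $h_0=\max_\alpha\beta_{Q_\alpha}$ on the ball of radius $2$ around $x$. The isometry $g_s=\omega e^{sH_0}\omega^{-1}$ increases every $\beta_{Q_\alpha}$ by $s$, and therefore $h(g_sx)=h(x)+s$ for small $s$. The curve $g_sx$ has bounded speed, which proves (1).
\end{proof}

By part (2) and a volume comparison,
\begin{equation}\label{trivial-count}
\#\{\gamma\in\Gamma\colon d(x,\gamma x)\le R\}\le Ce^{C(R+h(x))}.
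\end{equation}
Let $\cN(x,R)$ be the number of elliptic elements in this set.

\begin{lem}\label{lem-count}
Uniformly in $x$, we have $\cN(x,R)=0$ for $R<c$ and $\cN(x,R)\le Ce^{CR}$ for all $R$. For every $\eps>0$,
\[
\int_X\cN(x,R)\,dx\ll_\eps e^{(v+\eps)R}.
\]
\end{lem}

\begin{proof}
If $\cN(x,R)\neq0$, then $h(x)\le C(1+R)$. For $R\le1$ this confines $x$ to a compact set, on which the injectivity radius is bounded below. This gives the first claim, and \eqref{trivial-count} gives the second.

For the integral, cover $\{h\le C(1+R)\}$ by polynomially many balls of a fixed radius $r_0$. Lift one of them bijectively to a measurable set $D\subset B(x_i,r_0)\subset\wX$. The translates $\gamma D$ are disjoint, so
\[
\int_D\cN(x,R)\,dx\le\sum_{\gamma\in\Gamma}\vol\big(\gamma D\cap B(x_i,R+r_0)\big)\le\vol B(x_i,R+r_0).\qedhere
\]
\end{proof}

\section{Orbital integrals of the heat kernel}\label{sec-orb}

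Let $H_t^q$ be the convolution kernel on $G$ of the heat operator on $V$-valued $q$-forms on $\wX$. Put $k_t=\sum_q(-1)^qq\tr H^q_t$. For a bounded class function $f$ on $\Gamma$ supported on the elliptic elements, put
\begin{equation}\label{theta}
\vartheta_f(t)=\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma}f(\gamma)k_t(g^{-1}\gamma g)\,dg .
\end{equation}
This converges absolutely by \eqref{gauss} and Lemma \ref{lem-count}.

Let $\gamma$ be elliptic. After conjugation in $G$, its centralizer is a $\theta$-stable Cartan subgroup $G_\gamma=T_cA$, with $T_c\subset K_\infty$ and $A=\exp\af$, $\af\subset\pf$. Write $\gamma=\gamma_ce^Y$ accordingly. The translation length $|\gamma|=\|Y\|$ is at least $c$ by Lemma \ref{lem-count}. We call $\gamma$ \emph{fundamental} if $\dim A=1$. If $\gamma$ is not fundamental, we put $I(\gamma)=0$.

Suppose that $\gamma$ is fundamental. Then $\Gamma_\gamma$ is infinite cyclic, and we let $\iota(\gamma)$ be the index of $\langle\gamma\rangle$ in it. Let $\nf$ be the sum of the eigenspaces of $\ad Y$ with positive eigenvalue. Let $V_{j,\lambda}\subset H^j(\nf,V_\R)$ be the eigenspace of $Y/|\gamma|$ with eigenvalue $\lambda-\rho_1$. By Kostant's theorem \cite{Ko}, only values with $|\lambda|\ge b(\tau)$ occur. Put
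\begin{equation}\label{def-I}
\begin{split}
D(\gamma)&=e^{\rho_1|\gamma|}\,\big|\det(1-\Ad\gamma^{-1}\mid\nf)\big|,\\
I(\gamma)&=-\frac{1}{\iota(\gamma)D(\gamma)}\sum_{j,\lambda}(-1)^je^{-|\lambda||\gamma|}\tr(\gamma_c\mid V_{j,\lambda}).
\end{split}
\end{equation}

\begin{prop}\label{prop-orb}
We have $\sum_{\{\gamma\}}|I(\gamma)|<\infty$ and
\[
\int_0^\infty\vartheta_f(t)\,\frac{dt}t=\sum_{\{\gamma\}}f(\gamma)I(\gamma).
\]
\end{prop}

\begin{proof}
The computation of the orbital integrals follows the idea of \cite{MS}. Unfolding \eqref{theta} gives
\[
\vartheta_f(t)=\sum_{\{\gamma\}}f(\gamma)\vol(\Gamma_\gamma\bs G_\gamma)\,O_\gamma(k_t).
\]
We give $T_c$ volume one. Let $MA$ be the centralizer of $A$, let $P=MAN$ be a parabolic subgroup of $G$, and put $K_M=M\cap K_\infty$. If $\gamma$ is fundamental, we take $N=\exp\nf$. Harish-Chandra's descent formula reads
\begin{equation}\label{descent}
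O_\gamma(k_t)=\frac{e^{-\rho_P(Y)}}{|\det(1-\Ad\gamma^{-1}\mid\nf)|}\int_Mk_t^P(m^{-1}\gamma m)\,dm,
\qquad k_t^P(ma)=a^{\rho_P}\int_Nk_t(man)\,dn .
\end{equation}

We may assume in this computation that $\tau$ is irreducible over $\C$. For a representation $\nu$ of $K_\infty$, let $h_t^\nu$ be the trace of the kernel of $e^{t\Omega}$ on the associated bundle. Define $h_t^{M,\nu}$ in the same way for $M$. On left $N$-invariant sections, after division by $a^{\rho_P}$, the Casimir operator acts as $\Omega_M+\Omega_A-\|\rho_P\|^2$. Hence
\[
(h_t^\nu)^P(me^Y)=e^{-t\|\rho_P\|^2}(4\pi t)^{-\dim A/2}e^{-\|Y\|^2/4t}\,h_t^{M,\nu}(m).
\]
The right hand side depends additively on $\nu|_{K_M}$. As a $K_M$-module, $\pf\cong\af\oplus\pf_M\oplus\nf$. So $\sum_q(-1)^qq\Lambda^q\pf^*$ is the derivative at $z=1$ of
\[
(1-z)^{\dim A}\sum_q(-z)^q\Lambda^q(\pf_M\oplus\nf)^* .
\]
This derivative vanishes if $\dim A\ge2$, and then $O_\gamma(k_t)=0$.

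Let $\dim A=1$. As virtual $K_M$-modules, $\sum(-1)^j\Lambda^j\nf^*\otimes V=\sum(-1)^jV_{j,\lambda}$. By Kostant's theorem, $\Omega_M$ acts on $V_{j,\lambda}$ by $\tau(\Omega)+\rho_1^2-\lambda^2$. Kuga's formula for $G$ and for $M$ therefore gives
\[
k_t^P(me^Y)=-\frac{e^{-\|Y\|^2/4t}}{\sqrt{4\pi t}}\sum_{j,\lambda}(-1)^je^{-t\lambda^2}\,\mathrm e_t^{j,\lambda}(m),
\]
where $\mathrm e_t^{j,\lambda}$ is the supertrace of the heat kernel of the de Rham complex of $M/K_M$ with values in $V_{j,\lambda}$.

Since $\gamma$ is regular, $\gamma_c$ has exactly one fixed point on $M/K_M$, and this point is non-degenerate. By convexity, the displacement of $\gamma_c$ grows at least linearly away from it. The heat equation proof of the Lefschetz formula thus applies. The integral $\int_M\mathrm e_t^{j,\lambda}(m^{-1}\gamma_cm)\,dm$ converges absolutely. It does not depend on $t$, because its derivative is the supertrace of a supercommutator. As $t\to0$ it tends to $\tr(\gamma_c\mid V_{j,\lambda})$. We obtain
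\begin{equation}\label{orbital}
O_\gamma(k_t)=-\frac{1}{D(\gamma)}\,\frac{e^{-|\gamma|^2/4t}}{\sqrt{4\pi t}}\sum_{j,\lambda}(-1)^je^{-t\lambda^2}\tr(\gamma_c\mid V_{j,\lambda}).
\end{equation}
Now $\vol(\Gamma_\gamma\bs G_\gamma)=|\gamma|/\iota(\gamma)$, and
\[
\int_0^\infty\frac{e^{-|\gamma|^2/4t-t\lambda^2}}{\sqrt{4\pi t}}\,\frac{dt}{t}=\frac{e^{-|\lambda||\gamma|}}{|\gamma|}.
\]
Thus the class of $\gamma$ contributes $f(\gamma)I(\gamma)$. With absolute values inside the integral, it contributes at most $C\iota(\gamma)^{-1}e^{-(\rho_1+b(\tau))|\gamma|}$.

It remains to sum these bounds. If $|\gamma|\le R$, the set $\{x\colon d(x,\gamma x)\le R+2\}$ contains the tube of radius one around the axis of $\gamma$. Modulo $\Gamma_\gamma$, this tube has volume at least $c|\gamma|/\iota(\gamma)$. Unfolding the integral in Lemma \ref{lem-count}, we find that the fundamental classes satisfy
\[
\sum_{|\gamma|\le R}\iota(\gamma)^{-1}\ll_\eps e^{(v+\eps)R}.
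\]
Since $\rho_1+b(\tau)>v$, everything converges absolutely.
\end{proof}

\begin{lem}\label{lem-I}
Let $\gamma,\gamma'\in\Gamma$ be elliptic.
\begin{enumerate}
\item $I(\gamma^{-1})=I(\gamma)$.
\item If $\gamma$ and $\gamma'$ are conjugate in $\bG(\C)$, then $I(\gamma')$ is a positive multiple of $I(\gamma)$.
\item If $\gamma$ is fundamental, then $I(\gamma^i)\ne0$ for some $i\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
The heat operators are real and self-adjoint, so $k_t(g^{-1})=k_t(g)$. This gives (1).

If $\gamma'=g\gamma g^{-1}$, then $g^{-1}\bar g$ centralizes $\gamma$. So $\Ad g$ is an $\R$-isomorphism between the two centralizing tori. It carries $\gamma_c$, $Y$ and $\nf_\C$ to the corresponding objects for $\gamma'$. Hence only the factor $\iota$ in \eqref{def-I} can change, which proves (2).

For (3), note that the largest value of $\lambda$ occurs only for $j=0$, and the smallest only for $j=\dim\nf$. A fundamental Cartan subalgebra has no real roots, so $\dim\nf$ is even. All terms with maximal $|\lambda|$ therefore have the sign $+1$. As a function of $i$, the sum in \eqref{def-I} for $\gamma^i$ is thus a non-trivial linear combination of sequences $z^i$ with distinct $z\in\C^\times$. It cannot vanish for all $i\ge1$.
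\end{proof}

\section{Proof of Theorem \ref{theo-exact}}\label{sec-exact}

We apply the Cheeger--M\"uller theorem to a family of metrics on $Z$ and pass to the limit. Constants in this section may depend on $\sigma$ and $f$, but not on $R$.

\subsection{The double}
Choose a smooth function $\varphi$ on $\R$ with $\varphi=0$ on $(-\infty,0]$, $\varphi'>0$ on $(0,\infty)$, and $\varphi(1)=1$. For large $R$ put
\[
Z_R=\{(x,y)\in X\times\R\colon \varphi(h(x)-R)+y^2=1\}.
\]
By Lemma \ref{lem-height}, this is a smooth closed manifold, the double of $\{h\le R+1\}$. Together with its map to $X$, it is independent of $R$ up to diffeomorphism and homotopy, and we identify it with $Z$. We give it the induced metric and pull back the flat bundles with their metrics. It contains two isometric copies of $\{h\le R\}$.

Let $\widehat Z_R\subset\wX\times\R$ be the corresponding $\Gamma$-covering. Near $\widehat Z_R$ the defining function has bounded derivatives, and on $\widehat Z_R$ its gradient is bounded below. So $\widehat Z_R$ has bounded geometry and a tubular neighborhood of fixed width, uniformly in $R$. In particular, $\vol(Z_R)$ is bounded, and the volume of the part of $Z_R$ above $\{h\ge R'\}$ tends to zero uniformly in $R$ as $R'\to\infty$. For $z=(x,y)\in\widehat Z_R$ we have $d(z,\gamma z)\ge d(x,\gamma x)$.

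Let $\Delta_{R,\sigma}$ be the Hodge Laplacian on forms on $Z_R$ with values in $V\otimes\sigma$.

\begin{lem}\label{lem-gap}
Let $\sigma$ be cuspidal. For all large $R$ and all $t\ge1$,
\[
\Tr\big(e^{-t\Delta_{R,\sigma}}\big)\le Ce^{-ct}.
\]
\end{lem}

\begin{proof}
Lift a smooth form $\eta$ to $\widehat Z_R$. It satisfies $\tau(\gamma)^{-1}\gamma^*\eta=\sigma(\gamma)\eta$ for $\gamma\in\Gamma$. Let $z=(x,y)$ with $h(x)$ large, let $x=gK_\infty$ and $Q$ be as in Lemma \ref{lem-height}(4), and put $\eps=e^{-ch(x)}$. Translate by $g^{-1}$. On a ball of fixed radius, the hypersurface is then the graph of a function with bounded derivatives. In these coordinates each generator $\gamma$ of $\Gamma\cap N_Q$ acts by a map that is $O(\eps)$-close to the identity in $C^1$, and it acts on $V$ by $1+O(\eps)$. For a fixed small $r_0$ it follows that
\[
\|(\sigma(\gamma)-1)\eta\|_{L^2(B(z,r_0))}\le C\eps\,\|\eta\|_{H^1(B(z,2r_0))}.
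\]
The operators $\sigma(\gamma)$ have no common fixed vector. Hence
\[
e^{ch(x)}\|\eta\|_{L^2(B(z,r_0))}\le C\|\eta\|_{H^1(B(z,2r_0))}.
\]
This is trivially true also where $h$ is bounded. We square it and integrate over $z\in Z_R$. The balls in $\widehat Z_R$ have volumes bounded above and below, and $h$ is Lipschitz. Together with G\aa rding's inequality, we get
\begin{equation}\label{coercive}
\|\nabla\eta\|^2+\int_{Z_R}e^{ch}|\eta|^2\le C\big(\langle\Delta_{R,\sigma}\eta,\eta\rangle+\|\eta\|^2\big),
\end{equation}
where $\nabla$ is the natural unitary connection.

By the min-max principle and the Golden--Thompson inequality,
\[
\Tr\big(e^{-\Delta_{R,\sigma}}\big)\le C\Tr\big(e^{-c\nabla^*\nabla}\exp(-ce^{ch})\big).
\]
By \eqref{gauss} and \eqref{trivial-count}, the kernel of $e^{-c\nabla^*\nabla}$ is $O(e^{Ch})$ on the diagonal. So the right hand side is bounded uniformly in $R$.

It remains to bound the lowest eigenvalue from below. Suppose that there are normalized eigenforms on $Z_{R_i}$, $R_i\to\infty$, whose eigenvalues tend to zero. By \eqref{coercive} their $H^1$-norms are bounded and their mass does not escape to infinity. By Rellich's lemma, a subsequence converges to a harmonic form of $L^2$-norm one on $X\sqcup X$. This contradicts \eqref{no-harm}.
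\end{proof}

\subsection{Proof of part (1)}
By Lemma \ref{lem-gap}, $V\otimes\sigma$ is acyclic on $Z$. The closed half $\{y\ge0\}$ is a retract of $Z$ and is homotopy equivalent to $X$. Its complement is diffeomorphic to $X$. So for every local system on $X$,
\begin{equation}\label{double}
H^q(Z)\cong H^q(X)\oplus H^q_c(X).
\end{equation}
In particular $V\otimes\sigma$ is acyclic on $X$.

Let $\partial\overline X$ be the Borel--Serre boundary \cite{BS}. We claim that
\begin{equation}\label{boundary}
H^*(\partial\overline X,L\otimes\sigma_\lf)=0\qquad(\lf\nmid p).
\end{equation}
By Nakayama's lemma we may reduce the coefficients modulo $\lf$. The boundary is a finite union of closed faces, and the components of their intersections are classifying spaces of groups $\Gamma\cap Q$. By the Mayer--Vietoris and Hochschild--Serre spectral sequences, it suffices to treat the groups $\Gamma\cap N_Q$. Such a group acts unipotently on $L$. On $\sigma_\lf/\lf\sigma_\lf$ it acts through a $p$-group, and therefore still without invariants. So all composition factors of the coefficient module are non-trivial.

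Now a non-trivial irreducible finite-dimensional representation of a finitely generated nilpotent group has no cohomology. Indeed, this is clear if the center acts non-trivially. Otherwise it follows by induction on the nilpotency class, using the Hochschild--Serre spectral sequence for the center. This proves \eqref{boundary}.

By \eqref{double} and \eqref{boundary}, we have $H^q(Z,L\otimes\sigma_\lf)\cong H^q(\Gamma,L\otimes\sigma_\lf)^{2}$. For a generically acyclic based complex over a discrete valuation ring, the valuation of the torsion is $\sum(-1)^{q+1}\len H^q$. The choice of a basis of $V\otimes\sigma$ does not matter, because the Euler characteristic of $Z$ is zero. This gives \eqref{valuation}.

\subsection{Proof of part (2)}
Put
\[
\vartheta_R(t)=\sum_\sigma a_\sigma\sum_q(-1)^qq\Tr\big(e^{-t\Delta_{R,\sigma}}\mid q\text{-forms}\big)
=\int_{Z_R}\sum_{\gamma\in\Gamma}f(\gamma)k_t^R(z,\gamma)\,dz .
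\]
Here $k_t^R(z,\gamma)$ is the corresponding weighted trace of the heat kernel of $\widehat Z_R$ at $(z,\gamma z)$, with values in $V$, composed with $\gamma$. Only elliptic $\gamma$ contribute. By \eqref{gauss} and Lemma \ref{lem-count}, for fixed $t$ the inner sum is bounded and its tails are small, uniformly in $z$ and $R$. For $t\le1$ it is $O(e^{-c/t})$. Combined with Lemma \ref{lem-gap}, this gives
\begin{equation}\label{dominate}
|\vartheta_R(t)|\le Ce^{-c(t+1/t)},\qquad t>0 .
\end{equation}
For $z=(gK_\infty,\pm1)$ we have $k_t^R(z,\gamma)\to k_t(g^{-1}\gamma g)$ as $R\to\infty$. Hence $\vartheta_R(t)\to2\vartheta_f(t)$ for every $t$.

The manifold $Z_R$ is closed, oriented and of odd dimension, and $V\otimes\sigma$ is unimodular and acyclic. M\"uller's theorem \cite{Mu} states in this situation that
\[
\log|\cR(\sigma)|=\frac12\sum_q(-1)^qq\,\zeta_q'(0),
\]
where $\zeta_q$ is the zeta function of $\Delta_{R,\sigma}$ on $q$-forms. In view of \eqref{dominate},
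\[
\sum_\sigma a_\sigma\log|\cR(\sigma)|=\frac12\int_0^\infty\vartheta_R(t)\,\frac{dt}t .
\]
Let $R\to\infty$. Dominated convergence and Proposition \ref{prop-orb} give \eqref{exact}. \qed

\section{Test functions}\label{sec-test}

\subsection{The choice of a torus}

\begin{lem}\label{lem-torus}
There is an elliptic $\gamma_0\in\Gamma$ with $I(\gamma_0)\ne0$ whose centralizer $\bT$ is anisotropic over $\Q_p$.
\end{lem}

\begin{proof}
We use the construction of generic tori from \cite{PrR}. For a maximal torus $\bT_w$ over $\Q_w$, the set of regular semisimple elements of $\gf(\Q_w)$ with centralizer conjugate to $\bT_w$ is open and non-empty. By weak approximation in $\gf$, there is a maximal $\Q$-torus $\bT$ with prescribed conjugacy classes at finitely many places.

At infinity we prescribe a fundamental torus. At $p$ we prescribe an anisotropic one, which exists by \cite[Theorem 6.21]{PlR}. Let $E_0/\Q$ be a finite Galois extension that splits $\bG$. For each conjugacy class of $W$, take a further prime $p'$ with an embedding $E_0\to\Q_{p'}$, and prescribe an unramified torus with Frobenius in this class. Then the image of $\operatorname{Gal}(\overline\Q/E_0)$ in $W$ meets every conjugacy class, so it equals $W$. Since $\bG$ is $\Q$-simple, the Galois conjugates of any root of $\bT$ span $X^*(\bT)\otimes\Q$.

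The torus $\bT$ is anisotropic over $\Q$, so $\Gamma\cap\bT$ is cocompact in the non-compact group $\bT(\R)$. Let $\gamma\ne1$ be one of its elements. If a root were trivial on $\gamma$, then so would be its conjugates, and $\gamma$ would have finite order. Hence $\gamma$ is regular. It is thus elliptic and fundamental. By Lemma \ref{lem-I}(3) we can take for $\gamma_0$ a power of $\gamma$.
\end{proof}

Put $T_K=\bT(\Q_p)\cap K\cong\Z_p^r$. Let $T=T_K^{p^j}$, with $j$ chosen so that $\gamma_0\in T\setminus T^p$. Choose a compact open set $\cU\subset T$ of regular elements that contains $\gamma_0$ and is stable under $s\mapsto s^a$ for all $a\in\Z_p^\times$. We write $\sim$ for conjugacy in $K$. For $a\in\Z_p^\times$, let $[a]$ be the automorphism $\zeta\mapsto\zeta^a$ of $\Q(\mu_{p^\infty})$.

\subsection{Virtual characters}
The following construction is in the spirit of the theory of exceptional characters of Brauer and Suzuki. The map
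\begin{equation}\label{cover}
K/T_K\times\cU\to K,\qquad (x,s)\mapsto xsx^{-1},
\end{equation}
is a local analytic isomorphism with compact source. Its fiber over $g$ is in bijection with $\{s\in\cU\colon s\sim g\}$, a set with at most $|W|$ elements. Normalize the Haar measures of $K$ and $T$ to have mass one. For a locally constant class function $\Phi$ on $K$ and a continuous character $\chi$ of $T$, Weyl's integration formula reads
\begin{equation}\label{weyl}
\int_K\Phi(g)\sum_{s\in\cU,\ s\sim g}\chi(s)\,dg=\int_T\Phi(s)\chi(s)J(s)\,ds .
\end{equation}
Here $J(s)$ is a fixed power of $p$ times $\mathbf 1_\cU(s)\,|\det(1-\Ad s\mid\gf/\tf)|_p$, where $\tf$ is the Lie algebra of $\bT(\Q_p)$. The function $J$ is locally constant, takes rational values, and is invariant under $s\mapsto s^a$. So it has finitely many non-zero Fourier coefficients, and these are rational. Let $C_0\ge1$ be a common denominator, and put
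\[
f_\chi(g)=C_0\sum_{s\in\cU,\ s\sim g}\chi(s).
\]
This is a locally constant class function, so $f_\chi=\sum_\sigma a_\sigma(\chi)\tr\sigma$ is a finite sum. Clearly $[a]f_\chi=f_{\chi^a}$. If $\gamma\in\Gamma$ is conjugate to an element of $\cU$, then $\gamma$ is regular and its centralizer is anisotropic over $\Q_p$. So $f_\chi$ vanishes on the non-elliptic elements of $\Gamma$.

\begin{lem}\label{lem-integral}
We have $a_\sigma(\chi)\in\Z$, and $\sum_\chi|a_\sigma(\chi)|\le C$ with $C$ independent of $\sigma$.
\end{lem}

\begin{proof}
By \eqref{weyl}, $a_\sigma(\chi)=\int_TC_0J\chi\,\overline{\tr\sigma}$. This is the inner product of two virtual characters of $T$, hence an integer. By Parseval's identity and \eqref{weyl},
\[
\sum_\chi|a_\sigma(\chi)|\le\sum_\chi|a_\sigma(\chi)|^2=C_0^2\int_TJ^2|\tr\sigma|^2\le C_0^2\|J\|_\infty|W|\int_K|\tr\sigma|^2 .
\]
The last integral equals one.
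\end{proof}

\subsection{The constituents}
Let $\langle\cdot,\cdot\rangle$ be the Killing form on $\gf(\Q_p)$, and let $\psi$ be a character of $\Q_p$ with kernel $\Z_p$. Let $\tf^\vee\subset\tf$ be the lattice dual to $\log T$. For $\xi\in\tf^\vee$ put
\[
\chi_{\xi,n}(s)=\psi\big(p^{-n}\langle\xi,\log s\rangle\big).
\]
The next lemma is an elementary instance of Howe's orbit method \cite{Ho}.

\begin{lem}\label{lem-const}
Let $\Xi\subset\tf^\vee$ be a compact open set of regular elements. There are $k$ and $c>0$ such that the following holds for all large $n$ and all $\xi\in\Xi$. Every $\sigma$ with $a_\sigma(\chi_{\xi,n})\ne0$ is cuspidal, is trivial on $K_{n+k}$, and satisfies
\[
\dim\sigma\ge c\,p^{n(\dim\bG-r)/2}.
\]
\end{lem}

\begin{proof}
Write $\chi=\chi_{\xi,n}$. There is $m_0$ such that, over each of the finitely many cosets of $K_{m_0}$, the map \eqref{cover} is a trivial covering, possibly empty, with sections $g\mapsto(x_i(g),s_i(g))$ given by convergent power series. The derivative of $g\mapsto\langle\xi,\log s_i(g)\rangle$ along the left invariant vector field $Y$ is $\langle\Ad(x_i(g))\xi,Y\rangle$. To see this, conjugate so that $g\in\cU$ and $x_i(g)=1$. The claim is then clear for $Y\in\tf$. For $Y\in\tf^\perp$ both sides vanish, since $Y$ is tangent to the conjugacy class.

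Put $m=\lceil n/2\rceil+k$, where $k$ is a large constant. For $x\in K$, the formula
\[
\psi_x(\exp Y)=\psi\big(p^{-n}\langle\Ad(x)\xi,Y\rangle\big),\qquad Y\in p^m\mathfrak L,
\]
defines a character of $K_m$ that is trivial on $K_{n+k}$. In the Taylor expansion of $\langle\xi,\log s_i(g\exp Y)\rangle$, the terms of degree at least two lie in $p^{2m-C}\Z_p\subset p^n\Z_p$. Hence
\[
f_\chi(gg')=C_0\sum_i\chi(s_i(g))\,\psi_{x_i(g)}(g'),\qquad g\in K,\ g'\in K_m .
\]
So under right translation by $K_m$, the function $f_\chi$ involves only the characters $\psi_x$. The same is true of its convolution with $\tr\sigma$, which is a non-zero multiple of $\tr\sigma$. Therefore $\sigma|_{K_m}$ is a sum of characters $\psi_x$. These form a single $K$-orbit, so all of them occur. In particular $\sigma$ is trivial on $K_{n+k}$.

We have $\psi_x=\psi_1$ only if $\Ad(x)\xi-\xi\in p^{n-m-C}\mathfrak L$. The map $K/T_K\times\Xi\to\gf(\Q_p)$, $(x,\xi)\mapsto\Ad(x)\xi$, is a local analytic isomorphism with compact source. So these $x$ form a set of measure $O(p^{-(n-m)(\dim\bG-r)})$, uniformly in $\xi$. This bounds the number of distinct $\psi_x$ from below and gives the estimate for $\dim\sigma$.

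Finally, let $Q$ be one of finitely many representatives of the $\Gamma$-conjugacy classes of proper parabolic $\Q$-subgroups. The element $\Ad(x)\xi$ is regular with anisotropic centralizer, so it does not lie in $\operatorname{Lie}Q=\nf_Q^\perp$. By compactness, the norm of $\langle\Ad(x)\xi,\cdot\rangle$ on $\mathfrak L\cap\nf_Q$ is bounded below for $x\in K$ and $\xi\in\Xi$. For large $n$, every $\psi_x$ is therefore non-trivial on $\exp(p^m(\mathfrak L\cap\nf_Q))$. This group lies in the closure of $\Gamma\cap N_Q$ for large $m$, because that closure is open in $N_Q(\Q_p)$. Hence $\sigma$ is cuspidal.
\end{proof}

\section{Denominators in cyclotomic fields}\label{sec-denom}

Put $E_n=\Q(\mu_{p^n})$. For a non-zero element $u$ of a number field $E$ and a set $\cL$ of rational primes, put
\[
\|u\|_\cL=\frac1{[E:\Q]}\sum_{\ell\in\cL}\sum_{\lf\mid\ell}|\ord_\lf u|\log \mathrm N\lf .
\]
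This is independent of $E$ and Galois invariant, and it satisfies $\|uu'\|_\cL\le\|u\|_\cL+\|u'\|_\cL$. We write $\|u\|$ when $\cL$ is the set of all primes.

\begin{prop}\label{prop-denom}
Let $\kappa\colon T\to\R$ satisfy $\sum_s|\kappa(s)|<\infty$ and $\kappa(s^{-1})=\kappa(s)$. Let $\eta$ be a character of $T$ of order $p$ such that $\kappa\cdot(1-\eta)$ is not identically zero. Then there are a finite set $\Sigma\subset T\setminus\{1\}$ and $c>0$ with the following property. Let $n\ge2$, and let $\chi$ be a character of $T$ with $\chi^{p^{n-1}}=\eta$ and $\chi(s)^p\neq1$ for all $s\in\Sigma$. If $u\in E_n$ satisfies
\begin{equation}\label{conjugates}
[a]u=\exp\Big(\sum_{s\in T}\kappa(s)\big(1-\eta(s)^a\big)\chi(s)^a\Big)\qquad\text{for all }a\in\Z_p^\times,
\end{equation}
then $\|u\|\ge c$.
\end{prop}

\begin{proof}
Let $\cO_1$ be the ring of integers of $E_1$. Give $E_1\otimes\R$ the norm $|\cdot|$ that is the maximum over all complex embeddings. Regard $T$ as a discrete group, and consider the commutative Banach algebra $\mathcal A=\ell^1(T,E_1\otimes\R)$ under convolution. Let $\nu\in\mathcal A$ be given by $\nu(s)=\kappa(s)(1-\eta(s))$, and put $\phi_\pm=\exp(\pm\nu)\in\mathcal A$.

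\emph{Step 1: some value of $\phi_+$ or $\phi_-$ does not lie in $\cO_1$.} Suppose the contrary. Non-zero elements of $\cO_1$ have norm at least one, so $\phi_+$ and $\phi_-$ have finite support. They are then mutually inverse elements of the group ring $\cO_1[T]$. Since $T$ is torsion free and abelian, $\phi_+$ is supported at a single point. The automorphism $\phi^*(s)=\overline{\phi(s^{-1})}$ of $\mathcal A$ fixes $\nu$, hence also $\phi_+$, and so this point is $1$.

Now use the inclusion $E_1\subset\C$ and take Fourier transforms on the dual of the discrete group $T$. The function $\widehat\nu$ is real and $\exp\widehat\nu$ is constant. So $\widehat\nu$ is constant, and $\nu$ is supported at $1$. But $\nu(1)=0$, so $\nu=0$, contrary to the hypothesis.

Let $\phi$ be a translate of $\phi_+$ or $\phi_-$ such that $\phi(1)$ has distance $2\eps>0$ from $\cO_1$. Choose a finite set $\Sigma\subset T\setminus\{1\}$ with
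\[
\sum_{s\notin\Sigma\cup\{1\}}|\phi(s)|<\eps .
\]

\emph{Step 2: the coordinates of $u$.} Let $\chi$ and $u$ be as in the statement. The map $\phi'\mapsto\sum_s\phi'(s)\chi(s)$ is a continuous homomorphism $\mathcal A\to E_n\otimes\R$. By \eqref{conjugates} it sends $\phi_\pm$ to $u^{\pm1}$. So the image $w$ of $\phi$ is a root of unity times $u^{\pm1}$, and $\|w\|=\|u\|$.

Put $\pr=p^{1-n}\Tr_{E_n/E_1}$. This map fixes $\mu_p$ and kills all other elements of $\mu_{p^n}$. It therefore sends the ring of integers $\cO_n$ of $E_n$ into $\cO_1$. Let $\zeta$ generate $\mu_{p^n}$, and put
\[
w_j=\pr(\zeta^{-j}w)=\sum_{s\colon\chi(s)\in\zeta^j\mu_p}\phi(s)\chi(s)\zeta^{-j}.
\]
Then $|w_j|$ depends only on $j$ modulo $p^{n-1}$. By the choice of $\Sigma$,
\begin{equation}\label{coords}
\sum_{j\bmod p^{n-1}}|w_j|\le\|\phi\|_1,\qquad\operatorname{dist}(w_0,\cO_1)\ge\eps .
\end{equation}

\emph{Step 3: counting.} There is a set $S\subset\{0,\dots,p^{n-1}-1\}$ with
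\begin{equation}\label{sparse}
|S|\ge\frac{\eps\,p^{n-1}}{4\|\phi\|_1},\qquad\sum_{i\in S\setminus\{j\}}|w_{j-i}|<\eps\quad\text{for all }j\in S .
\end{equation}
To find it, select each index independently with probability $\eps/(2\|\phi\|_1)$. Given that $j$ is selected, the sum over the other selected indices has expectation at most $\eps/2$. It is thus smaller than $\eps$ with probability at least $1/2$. Discarding the indices for which this fails leaves a set whose expected size is at least the bound in \eqref{sparse}.

Let $c_i\in\{0,\pm1\}$ for $i\in S$, with $c_j\ne0$ for some $j$. By \eqref{coords} and \eqref{sparse},
\[
\pr\Big(\zeta^{-j}\sum_{i\in S}c_i\zeta^iw\Big)=c_jw_0+\sum_{i\in S\setminus\{j\}}c_iw_{j-i}\notin\cO_1 .
\]
Hence the $2^{|S|}$ numbers $\sum_{i\in S'}\zeta^iw$, $S'\subset S$, are distinct modulo $\cO_n$. The index $[\cO_n+w\cO_n:\cO_n]$ is the norm of the denominator ideal of $w$. We conclude that
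\[
\|u\|\ge\frac{|S|\log2}{(p-1)p^{n-1}}\ge\frac{\eps\log2}{4(p-1)\|\phi\|_1}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{theo-main} and \ref{theo-cusp}}\label{sec-proof}

\subsection{The torsion as a Fourier transform}
Define $\kappa_0\colon T\to\R$ by
\[
\kappa_0(s)=2C_0\sum_{\{\gamma\}\colon\gamma\sim s}I(\gamma)\quad\text{for }s\in\cU,\qquad\kappa_0(s)=0\quad\text{for }s\notin\cU .
\]
This function is summable by Proposition \ref{prop-orb}, and $\kappa_0(s^{-1})=\kappa_0(s)$ by Lemma \ref{lem-I}(1). Elements of $\Gamma$ that are conjugate in $K$ are conjugate in $\bG(\overline\Q)$. So by Lemma \ref{lem-I}(2), all terms of $\kappa_0(\gamma_0)$ have the sign of $I(\gamma_0)$. Hence $\kappa_0(\gamma_0)\ne0$.

Let $\chi$ have order $p^n$, and suppose that all constituents of $f_\chi$ are cuspidal. The same is then true of $f_{\chi^a}$ for $a\in\Z_p^\times$. Put
\[
R_\chi=\prod_\sigma\big(\cR(\sigma)\overline{\cR(\sigma)}\big)^{a_\sigma(\chi)}.
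\]
Since $V$ is defined over $\Q$, Reidemeister torsion commutes with Galois conjugation of $\sigma$. Thus $[a]R_\chi=R_{\chi^a}$, and $R_\chi$ lies in the maximal real subfield $E_n^+$ of $E_n$. Theorem \ref{theo-exact}(2) gives
\begin{equation}\label{fourier}
[a]R_\chi=\exp\Big(\sum_{s\in T}\kappa_0(s)\chi(s)^a\Big),\qquad a\in\Z_p^\times .
\end{equation}

\subsection{Removing the primes that do not split}
Let $n\ge3$, and let $\cL_n$ be the set of primes $\ell\equiv\pm1\pmod{p^n}$. The group $\operatorname{Gal}(E_n^+/\Q)=(\Z/p^n)^\times/\{\pm1\}$ is cyclic. For each prime $p'$ dividing its order, choose $a_{p'}\in\Z_p^\times$ whose image has order $p'$. We take $a_p=1+p^{n-1}$. For $p'\ne p$ we take a root of unity that does not depend on $n$. Put
\[
u_\chi=R_\chi^{\prod_{p'}(1-[a_{p'}])}.
\]
If $\ell\notin\cL_n$, the decomposition group of $\ell$ in $E_n^+$ is non-trivial, so it contains some $[a_{p'}]$. As $u_\chi=y/[a_{p'}]y$ with $y\in E_n^+$, the number $u_\chi$ is a unit at all primes above $\ell$. Therefore
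\begin{equation}\label{split-only}
\|u_\chi\|=\|u_\chi\|_{\cL_n}\le C\|R_\chi\|_{\cL_n}.
\end{equation}

By \eqref{fourier}, the number $u_\chi$ satisfies \eqref{conjugates} with $\eta=\chi^{p^{n-1}}$ and
\[
\kappa(s)=\sum_{\mathcal P}(-1)^{|\mathcal P|}\kappa_0\big(s^{1/a_{\mathcal P}}\big),\qquad a_{\mathcal P}=\prod_{p'\in\mathcal P}a_{p'} .
\]
Here $\mathcal P$ runs over the sets of primes $p'\ne p$ as above. The function $\kappa$ is summable, symmetric and independent of $n$.

We claim that $\kappa(\gamma_0)\ne0$. If $\mathcal P\ne\emptyset$, then $1/a_{\mathcal P}$ is a root of unity different from $\pm1$, so it is algebraic and irrational. The matrix $\gamma_0$ has an algebraic eigenvalue $z$ with $0<|z-1|_p\le p^{-2}$. By Mahler's theorem \cite{Ma}, a quotient of two non-zero $p$-adic logarithms of algebraic numbers is rational or transcendental. So the eigenvalue $z^{1/a_{\mathcal P}}$ of $\gamma_0^{1/a_{\mathcal P}}$ is transcendental, and this matrix is not conjugate to any element of $\Gamma$. Hence $\kappa(\gamma_0)=\kappa_0(\gamma_0)\neq0$.

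\subsection{Completion of the proof}
Since $\gamma_0\notin T^p$, there is a character $\eta$ of order $p$ with $\eta(\gamma_0)\ne1$. Let $\Sigma$ be the set that Proposition \ref{prop-denom} attaches to $\kappa$ and $\eta$. The $\xi\in\tf^\vee$ with $\chi_{\xi,1}=\eta$ form a non-empty open set. Choose in it a non-empty compact open subset $\Xi$ that avoids the root hyperplanes and the hyperplanes $\langle\xi,\log s\rangle=0$ for $s\in\Sigma$.

For large $n$, the set $\mathcal X_n=\{\chi_{\xi,n}\colon\xi\in\Xi\}$ has at least $cp^{nr}$ elements. Lemma \ref{lem-const} and Proposition \ref{prop-denom} apply to each of them. With \eqref{split-only} we obtain
\begin{equation}\label{lower}
\|R_\chi\|_{\cL_n}\ge c\qquad\text{for all }\chi\in\mathcal X_n .
\end{equation}

Let $\mathcal S_n$ be the set of all constituents of the $f_\chi$ with $\chi\in\mathcal X_n$. They are cuspidal representations of $K/K_{n+k}$. Let $E=\Q(\mu_{p^j})$ be a splitting field of this group, and for cuspidal $\sigma$ put
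\[
\mathrm t(\sigma)=\frac1{[E:\Q]}\sum_q\sum_{\ell\in\cL_n}\sum_{\lf\mid\ell}\len H^q(\Gamma,L\otimes\sigma_\lf)\,\log\mathrm N\lf .
\]
By \eqref{valuation}, $\|\cR(\sigma)\|_{\cL_n}\le2\,\mathrm t(\sigma)$. We sum \eqref{lower} over $\chi$ and use Lemma \ref{lem-integral}. This gives
\begin{equation}\label{sum-t}
c\,p^{nr}\le4\sum_{\sigma\in\mathcal S_n}\mathrm t(\sigma)\sum_\chi|a_\sigma(\chi)|\le C\sum_{\sigma\in\mathcal S_n}\mathrm t(\sigma).
\end{equation}
For $\lf\nmid p$, the regular representation of the $p$-group $K/K_{n+k}$ over $\cO_{E,\lf}$ is $\bigoplus_\sigma\sigma_\lf^{\dim\sigma}$. Shapiro's lemma yields
\[
e_{n+k}H^q(\Gamma_{n+k},L)\otimes\cO_{E,\lf}\cong\bigoplus_{\sigma\ \mathrm{cuspidal}}H^q(\Gamma,L\otimes\sigma_\lf)^{\dim\sigma}.
\]
By \eqref{sum-t} and the dimension bound of Lemma \ref{lem-const}, it follows that
\[
\sum_q\sum_{\ell\in\cL_n}\log\big|e_{n+k}H^q(\Gamma_{n+k},L)[\ell^\infty]\big|
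\ge\sum_{\sigma\in\mathcal S_n}\mathrm t(\sigma)\dim\sigma\ge c\,p^{n(\dim\bG+r)/2}.
\]
Since $[\Gamma_0:\Gamma_{n+k}]\le Cp^{n\dim\bG}$, this proves Theorem \ref{theo-main} and the first assertion of Theorem \ref{theo-cusp}. The second assertion follows, again by Shapiro's lemma, from Theorem \ref{theo-exact}(1) and \eqref{boundary}. \qed

\subsection{Proof of Corollary \ref{cor-ex}}
The condition $b(\tau)>b_0$ is unchanged if the metric is rescaled. We use curvature $-1$ in case (1) and the trace form in cases (2) and (3). The data are as follows.
\[
\begin{array}{c|c|c|c|c|c}
G&H_1&b(\tau)&\rho_1&v&(\dim\bG+r)/2\\ \hline
\SL(2,\C)&(1,-1)/2&|a_1-a_2|/2&1&2&4\\
\SL(3,\R)&(1,1,-2)/\sqrt6&|a_1-a_2|/\sqrt6&3/\sqrt6&2\sqrt2&5\\
\SL(4,\R)&(1,1,-1,-1)/2&|a_1-a_3|/2&2&2\sqrt5&9
\end{array}
\]
The condition becomes $|a_1-a_2|>2$, $|a_1-a_2|>4\sqrt3-3$ and $|a_1-a_3|>4\sqrt5-4$, respectively. These are the stated hypotheses.

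It remains to determine the degree. Let $r_\Q$ be the $\Q$-rank. By \cite{BS}, the group $\Gamma_n$ has cohomological dimension $d-r_\Q$. By Poincar\'e duality, compactly supported cohomology then vanishes in degrees below $r_\Q$. By Theorem \ref{theo-cusp}, the groups $e_nH^q(\Gamma_n,L/\ell L)$, $\ell\ne p$, agree with their compactly supported versions. So they vanish unless $r_\Q\le q\le d-r_\Q$. Non-zero $\ell$-torsion in degree $q$ produces classes modulo $\ell$ in degrees $q-1$ and $q$. This forces $q=2$ in case (1) and $q=3$ in case (2). \qed

\subsection{Proof of Corollary \ref{cor-hecke}}
The unit group of $\cO_F$ is finite. So for large $n$, one component of $Y_n$ is $\Gamma_n\bs\wX$. The other components can be represented by adeles that are trivial at $p$. They are quotients of $\wX$ by congruence subgroups of $\SL(N,F)$ that differ from $\Gamma_n$ only in their level away from $p$.

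The group $K$ acts on $Y_n$, preserves each component, and commutes with the Hecke operators away from $p$. By strong approximation for $N_Q$, cuspidality has the same meaning on every component: there are no vectors fixed by $K\cap N_Q(\Q_p)$. Theorem \ref{theo-cusp}, applied to each component, gives $e_nH^*(Y_n,V)=0$. It also gives $e_nH^*(Y_n,L\otimes\overline\F_\ell)\ne0$ for infinitely many $\ell$ and suitable $n$. This space is finite dimensional and stable under the commutative Hecke algebra away from $p\ell$, so it contains an eigenclass. \qed

\end{document}
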